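\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\GG}{\mathrm{G}\Gamma_c}
\newcommand{\tG}{\tilde G}
\newcommand{\tH}{\tilde H}
\newcommand{\bY}{\mathbf{Y}}
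\newcommand{\loc}[2]{\langle #1,#2\rangle}

\title{The refined Brou\'e conjecture for finite linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kessar and Linckelmann's refinement of Brou\'e's abelian defect group conjecture for all blocks of $\GL_n(q)$, $\SL_n(q)$, $\PGL_n(q)$ and $\PSL_n(q)$, at every prime and over every complete discrete valuation ring. More generally, we prove it for the quotient by a group of scalars of any group between $\SL_n(q)$ and $\GL_n(q)$. In non-defining characteristic the equivalences can be chosen compatibly with Galois, diagonal and field automorphisms.
\end{abstract}

\section{Introduction}

Brou\'e's abelian defect group conjecture is traditionally stated over coefficient rings that are large enough. Kessar and Linckelmann \cite{KL} suggested that this restriction can be dropped.

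\begin{conjecture}[The refined Brou\'e conjecture]\label{conj}
Let $\cO$ be a complete discrete valuation ring with residue field of characteristic $\ell$, and let $G$ be a finite group. Let $b$ be a block of $\cO G$ with an abelian defect group $P$, and let $c$ be its Brauer correspondent. Then $\cO Gb$ and $\cO N_G(P)c$ are splendidly Rickard equivalent.
\end{conjecture}

The refinement accounts for the Galois-theoretic versions of the counting conjectures in the abelian defect case \cite{KL,Boltje,H24}. It is known for blocks with cyclic \cite{KL} or Klein four \cite{HKlein} defect groups, for symmetric \cite{CR} and alternating \cite{HAlt} groups, for RoCK blocks of their double covers \cite{DH}, and for $\SL_2(q)$ and $\GL_2(q)$ in defining characteristic \cite{HLZ2}.

For $\GL_n(q)$ with $\ell\nmid q$, Chuang and Rouquier \cite[Theorem 7.20]{CR} proved Brou\'e's conjecture over large enough rings. Huang, Li and Zhang \cite[Theorem 1.2]{HLZ} proved Conjecture \ref{conj} for the unipotent blocks. They also treated the blocks for which the linear character occurring in the Jordan decomposition takes its values in $\cO$, showed that this condition can fail, and left the general case open \cite[Question 5.1, Theorem 5.4, Example 5.5]{HLZ}. We settle that case, together with the other linear groups.

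Throughout, $\ell$ is a prime, $q$ is a prime power and $k$ is an algebraic closure of $\F_\ell$. Our main result is as follows.

\begin{theorem}\label{main}
Let $\SL_n(q)\le G\le\GL_n(q)$, and let $Z$ be a subgroup of $G$ consisting of scalar matrices. Then Conjecture \ref{conj} holds for $G/Z$, for every $\ell$, every $\cO$ and every block with abelian defect groups.
\end{theorem}

We know of no earlier proof for all blocks of $\SL_n(q)$ or $\PSL_n(q)$ even when the residue field is algebraically closed. For $\ell\nmid q$ we prove an equivariant statement. Let $\Sigma(G/Z)$ be the group of ring automorphisms of $k[G/Z]$ of the form
\begin{equation}\label{alpha}
\alpha(xg)=\tau(x)\,\lambda(g)\,\gamma g\gamma^{-1}\qquad(x\in k,\ g\in G/Z).
\end{equation}
Here $\tau\in\Gal(k/\F_\ell)$, $\gamma\in\Gamma\mathrm L_n(q)$, and $\lambda=\chi\circ\det$ for a character $\chi:\F_q^\times\to k^\times$ that is trivial on $\det Z$.

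\begin{theorem}\label{equiv}
Let $G$ and $Z$ be as in Theorem \ref{main}, and let $\ell\nmid q$. For each block $b$ of $k[G/Z]$ and each abelian defect group $P$ of $b$, one can choose a splendid Rickard complex $X_{b,P}$ for $b$ and its Brauer correspondent in $N_{G/Z}(P)$ in such a way that ${}^\alpha X_{b,P}$ is homotopy equivalent to $X_{\alpha(b),\gamma P\gamma^{-1}}$ for every $\alpha\in\Sigma(G/Z)$.
\end{theorem}

Combining Theorem \ref{main} with \cite[Theorem 1.4]{Boltje} and \cite[Theorem 1]{H24} gives the following.

\begin{corollary}
Every block of $G/Z$ with abelian defect groups satisfies Turull's refinement of the Alperin--McKay conjecture and the blockwise form of Navarro's refinement of Alperin's weight conjecture.
\end{corollary}

The next two remarks describe the proof and its sources.

\begin{remark}
The individual steps of the Chuang--Rouquier construction need not be defined over the field of definition of $b$, so we do not descend them one at a time. Instead we consider equivalences from $b$ to arbitrary blocks with normal defect group, up to splendid Morita equivalence on the local side. Composing such an equivalence with the inverse of its own Brauer construction removes this ambiguity (Proposition \ref{normalise}). An invariant class of equivalences therefore gives an invariant complex, which descends by Lang's theorem. The same device removes the choice of a grading when we pass from $\GL_n(q)$ to $\SL_n(q)$.

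That Brauer constructions of splendid complexes give local equivalences goes back to Rickard \cite{Ri96}; see also \cite{BP,Ruh}. Descent of Galois-stable modules and complexes is studied in \cite{KL,Miller}. The use of gradings to reach normal subgroups is due to Marcus \cite{Ma96,Ma04}. Criteria for invariance in terms of one-sided complexes appear in \cite[\S4]{CrR}.
\end{remark}

\begin{remark}
Invariant classes are constructed in two stages. In Section \ref{s:unip} we follow the construction of \cite{CR} for unipotent blocks and show that it is stable under field automorphisms as well as Galois automorphisms; the Galois part is the subject of \cite{HLZ}. In Section \ref{s:jordan} we use the Jordan decomposition of Bonnaf\'e, Dat and Rouquier \cite{BDR}. Its homotopy type depends on a parabolic subgroup (Example \ref{ex}), and we single out parabolic subgroups for which the complex is canonical. Equivariance of the corresponding Morita equivalence was studied by Ruhstorfer \cite{Ruh}.
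\end{remark}

\section{Preliminaries}

\subsection{Notation}

Groups are finite unless they are written in boldface, modules are finitely generated and complexes are bounded. A block is a primitive central idempotent. We write $\otimes_H$ for the tensor product over the group algebra of $H$, $\boxtimes$ for the outer tensor product, $X^*$ for the dual and $\simeq$ for homotopy equivalence. A complex over $k$ is \emph{reduced} if it has no non-zero contractible summand. By the Krull--Schmidt theorem, every complex is homotopy equivalent to a reduced one, which is unique up to isomorphism.

\subsection{Splendid Rickard equivalences}

Let $\Lambda$ be a field of characteristic $\ell$ or a ring $\cO$ as in Conjecture \ref{conj}. Call a $(\Lambda G,\Lambda H)$-bimodule \emph{splendid} if it is an $\ell$-permutation module for $G\times H^\op$ and is projective on each side. Over $k$, these are the direct summands of the modules $kU$, where $U$ is a finite biset on which each of $G$ and $H$ acts freely.

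Let $e\in\Lambda G$ and $f\in\Lambda H$ be central idempotents. A complex $X$ of splendid $(\Lambda Ge,\Lambda Hf)$-bimodules is a \emph{splendid Rickard complex for $(e,f)$} if
\[
X\otimes_HX^*\simeq\Lambda Ge\qquad\text{and}\qquad X^*\otimes_GX\simeq\Lambda Hf .
\]
This is the definition used in \cite{HLZ}; concerning vertices, see \cite[\S7.1.2]{CR}. It is equivalent to require that the canonical maps $\Lambda Ge\to\End^\bullet_{H^\op}(X)$ and $\Lambda Hf\to\End^\bullet_G(X)$ be homotopy equivalences of complexes of bimodules, or that $X$ have some two-sided inverse up to homotopy among complexes of splendid bimodules. If $X$ lies in degree $0$, we call it a \emph{splendid Morita bimodule}. A splendid Rickard complex matches the blocks in $e$ with those in $f$. If $e$ is a block, the complex is indecomposable in the homotopy category.

\begin{theorem}[{\cite[Theorem 5.2]{Ri96}; see \cite[Theorem 2.1]{HLZ}}]\label{lift}
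Let $k_0$ be a finite field of characteristic $\ell$. Every splendid Rickard complex over $k_0$ lifts to a splendid Rickard complex over the ring of Witt vectors $W(k_0)$.
\end{theorem}

\subsection{Actions of monomial isomorphisms on bimodules}

A ring isomorphism $\alpha:kG\to kG'$ is \emph{monomial} if
\[
\alpha(xg)=\tau(x)\theta(g)\varphi(g)\qquad(x\in k,\ g\in G)
\]
for some $\tau\in\Gal(k/\F_\ell)$, some character $\theta:G\to k^\times$ and some group isomorphism $\varphi:G\to G'$. Let $\beta:kH\to kH'$ be monomial with the same $\tau$. A $(kG,kH)$-bimodule $M$ becomes a $(kG',kH')$-bimodule ${}^\alpha M^\beta$ by the rule $\alpha(a)\cdot m\cdot\beta(a')=ama'$. We write ${}^\alpha M$ when $\beta$ is a restriction of $\alpha$.

Transport commutes with tensor products and duals. Since $\theta$ is trivial on $\ell$-subgroups, it also preserves splendid bimodules and commutes with Brauer constructions. If $\tau=1$, then $kG'$, with $kG$ acting on the right through $\alpha$, is a splendid Morita bimodule.

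\subsection{The Brauer construction for bimodules}

Let $P\le G$ and $Q\le H$ be $\ell$-subgroups. For an isomorphism $\psi:Q\to P$ put $\Delta\psi=\{(\psi(y),y^{-1})\mid y\in Q\}\le G\times H^\op$. For a splendid $(kG,kH)$-bimodule $M$, let $M(\Delta\psi)$ be the Brauer construction and set
\[
M\loc PQ=\bigoplus_{\psi:Q\xrightarrow{\sim}P}M(\Delta\psi).
\]
This is a $(kN_G(P),kN_H(Q))$-bimodule, and it is an additive functor of $M$. If $M=kU$ with $U$ free on each side, then $M\loc PQ$ has the basis $\{u\in U\mid Pu=uQ\}$. Hence $M\loc PQ$ is always splendid. An element $z\in Z(kG)$ acts on it as $\Br_P(z)$, and similarly on the right. In particular $(kGb)\loc PP=kN_G(P)\Br_P(b)$. The following formulas are well known; compare \cite{BP}.

\begin{lemma}\label{brauer}
For splendid bimodules $M$ and $M'$ there are natural isomorphisms
\begin{enumerate}
\item[\rm(i)] $(M\otimes_HM')\loc PR\cong\bigoplus_Q M\loc PQ\otimes_{N_H(Q)}M'\loc QR$, where $Q$ runs over representatives of the conjugacy classes of $\ell$-subgroups of $H$;
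\item[\rm(ii)] $M^*\loc QP\cong M\loc PQ^*$;
\item[\rm(iii)] $M\loc PQ(\Delta\psi)\cong M(\Delta\psi)$ for every isomorphism $\psi:Q\to P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Natural maps are induced, respectively, by the tensor product of fixed points, by the evaluation pairing, and by the inclusion $M(\Delta\psi)\subseteq M\loc PQ^{\Delta\psi}$. It suffices to check that they are bijective for $M=kU$ and $M'=kU'$. This is clear for (ii) and (iii).

For (i), let $[u,u']\in U\times_HU'$ satisfy $P[u,u']=[u,u']R$. By freeness there is a unique subgroup $Q\le H$ with $Pu=uQ$ and $Qu'=u'R$. Replacing $(u,u')$ by $(uh,h^{-1}u')$ replaces $Q$ by $h^{-1}Qh$. So the map is a bijection on bases.
\end{proof}

\begin{lemma}\label{local}
Let $X$ be a splendid Rickard complex for blocks $b$ of $kG$ and $c$ of $kH$, with defect groups $P$ and $Q$. Then $P\cong Q$, and $X\loc PQ$ is a splendid Rickard complex for $(\Br_P(b),\Br_Q(c))$. If $X$ is a bimodule, $P\trianglelefteq G$ and $Q\trianglelefteq H$, then $X\loc PQ\cong X$.
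\end{lemma}

\begin{proof}
Lemma \ref{brauer} gives $kN_G(P)\Br_P(b)\simeq\bigoplus_SX\loc PS\otimes_{N_H(S)}X\loc PS^*$. A summand can be non-zero only if $S\cong P$ and $\Br_S(c)\ne0$. So $P$ embeds in $Q$, and by symmetry $P\cong Q$. Only the class of $Q$ contributes to the sum. Arguing in the same way with $X^*\otimes_GX$ proves the first assertion.

In the last situation, $X$ and $X\loc PQ$ are both splendid Morita bimodules for $(b,c)$, hence indecomposable. Their vertices are twisted diagonal subgroups of order at most $|Q|$. By Lemma \ref{brauer}(iii) they have the same non-zero Brauer construction at some $\Delta\psi$ with $\psi:Q\to P$, so $\Delta\psi$ is a vertex of both. An indecomposable $\ell$-permutation module is determined by its Brauer construction at a vertex \cite{Br85}.
\end{proof}

\section{On local models of blocks}

\subsection{Normalisation and descent}

A \emph{model} of a block $b$ of $kG$ is a splendid Rickard complex $X$ for $(b,c)$, where $c$ is a block of some $kH$ whose defect group is normal in $H$. Two models $X$ and $X'$ are \emph{equivalent} if $X'\simeq X\otimes_HM$ for a splendid Morita bimodule $M$. We write $[X]$ for the class of $X$.

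For a monomial isomorphism $\alpha:kG\to kG'$ put $\alpha[X]=[{}^\alpha X^\beta]$, where $\beta$ is any monomial isomorphism on $kH$ with the same $\tau$. This is a class of models of $\alpha(b)$, and it does not depend on $\beta$. Inner automorphisms of $G$ fix every class. If $Y$ is a splendid Rickard complex for blocks $(b',b)$, we put $Y\otimes[X]=[Y\otimes_GX]$. Outer tensor products of classes are defined likewise. Both operations commute with transport.

A \emph{family} on $G$ is a function $\Omega$ assigning a class of models of $b$ to each block $b$ of $kG$ with abelian defect groups. It is \emph{invariant} under a group $\Sigma$ of monomial automorphisms if $\alpha\Omega(b)=\Omega(\alpha(b))$ for all $\alpha\in\Sigma$ and all $b$.

\begin{proposition}\label{normalise}
Let $\omega$ be a class of models of $b$, and let $P$ be a defect group of $b$. Choose $X\in\omega$, with $c$ and $H$ as above, and let $Q$ be the defect group of $c$. Then
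\[
\omega_P:=X\otimes_HX\loc PQ^*
\]
is a splendid Rickard complex for $(b,\Br_P(b))$, and its homotopy type depends only on $\omega$ and $P$. For every monomial isomorphism $\alpha$ we have ${}^\alpha(\omega_P)\simeq(\alpha\omega)_{\varphi(P)}$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{local}. Let $X'\simeq X\otimes_HM$, and let $Q'$ be the normal defect group on the right of $X'$. Lemmas \ref{brauer} and \ref{local} give
\[
X'\loc P{Q'}\simeq X\loc PQ\otimes_HM\loc Q{Q'}\cong X\loc PQ\otimes_HM .
\]
So $M$ cancels in $X'\otimes X'\loc P{Q'}^*$. The last assertion is transport of structure.
\end{proof}

\begin{proposition}\label{descent}
Conjecture \ref{conj} holds for $G$ at the prime $\ell$ if and only if $G$ has a family invariant under $\Gal(k/\F_\ell)$.
\end{proposition}

\begin{proof}
Let $\Omega$ be an invariant family, and let $\cO,b,P,c$ be as in the conjecture. The coefficients of the reduction $\bar b$ of $b$ generate a finite subfield $k_0$ of the residue field. Embed $k_0$ in $k$. Then $\bar b=b_1+\dots+b_t$, where the $b_i$ form one $\Gal(k/k_0)$-orbit of blocks of $kG$. Each $b_i$ has defect group $P$, and $\bar c=\sum_i\Br_P(b_i)$.

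Let $X$ be the reduced form of $\bigoplus_i\Omega(b_i)_P$, and let $\tau(x)=x^{|k_0|}$. By Proposition \ref{normalise}, ${}^\tau X\cong X$. So there is a $\tau$-semilinear bijection $\Phi$ of $X$ that commutes with the differential and with $G\times N_G(P)^\op$. By Lang's theorem for the general linear group, each term of $X$ has a basis fixed by $\Phi$. Thus the fixed points form a complex $X_0$ over $k_0$ with $k\otimes_{k_0}X_0\cong X$.

Being projective, being an $\ell$-permutation module, and being contractible can all be tested after a field extension. Applying this to the terms of $X_0$ and to the cones of the canonical maps, we see that $X_0$ is a splendid Rickard complex for $(\bar b,\bar c)$. Lift it to $W(k_0)$ by Theorem \ref{lift}. By Hensel's lemma, the inclusion of $k_0$ in the residue field lifts to a homomorphism $W(k_0)\to\cO$, whatever the characteristic of $\cO$. Central idempotents lift uniquely, so extending scalars gives a splendid Rickard complex for $(b,c)$.

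Conversely, assume the conjecture for $G$. Choose one block $b$ in each Galois orbit of blocks of $kG$ with abelian defect groups, and let $k_0$ be the field generated by its coefficients. The conjecture over $W(k_0)$ gives a model of $b$ defined over $k_0$. Its class is fixed by $\Gal(k/k_0)$, which is the stabiliser of $b$. Transport this class along the orbit.
\end{proof}

\subsection{Normal subgroups and central quotients}

Let $G\trianglelefteq\tG$ with $A=\tG/G$ abelian. Let $\tH\le\tG$, put $H=\tH\cap G$, and let $A_0$ be the image of $\tH$ in $A$. A complex $X$ of $(k\tG,k\tH)$-bimodules is \emph{$A$-graded} if $X=\bigoplus_{a\in A}X_a$ as a complex, with $gX_ah=X_{\bar ga\bar h}$ for $g\in\tG$ and $h\in\tH$.

\begin{lemma}\label{graded}
Let $e\in kG$ and $f\in kH$ be idempotents that are central in $k\tG$ and $k\tH$ respectively. Let $X$ be an $A$-graded splendid Rickard complex for $(k\tG e,k\tH f)$, and let $b$ be a block of $kGe$. Regard $bX$ as a complex of $(kG,kH)$-bimodules. Then $bX$ is not contractible, and each non-contractible indecomposable summand of $bX$ is a splendid Rickard complex for $b$ and a block of $kHf$. Any two such summands $Y,Y'$ satisfy $Y'\simeq Y\otimes_H(kH)h$ for some $h\in\tH$.
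\end{lemma}

\begin{proof}
We have $X\cong k\tG\otimes_GX_a$ for each $a$, and $X\cong\bigoplus_{a\in A/A_0}X_a\otimes_Hk\tH$, where $a$ runs over coset representatives. The two canonical maps for $X$ are graded. Their components of degree $1\in A$ are
\[
kHf\longrightarrow\End^\bullet_G(X_a),\qquad kGe\longrightarrow\bigoplus_{a\in A/A_0}\End^\bullet_{H^\op}(X_a).
\]
These are direct summands of homotopy equivalences, so they are homotopy equivalences of complexes of bimodules.

The second map gives $kGb\simeq\bigoplus_{a\in A/A_0}bX_a\otimes_H(bX_a)^*$. Since $kGb$ is indecomposable, one summand is homotopy equivalent to $kGb$ and the others are contractible. By adjunction, a complex $Y$ of splendid bimodules is a summand of $Y\otimes Y^*\otimes Y$. Hence $bX_a\simeq0$ for all $a$ outside one coset of $A_0$.

Let $Y=bX_a$ with $a$ in that coset. By the first map, $Y^*\otimes_GY$ is a summand of $kHf$ up to homotopy, so $Y^*\otimes_GY\simeq kHc$ for a central idempotent $c$. Therefore $Y\simeq Yc$ is a splendid Rickard complex, $c$ is a block, and $Y$ is indecomposable up to homotopy. Finally $bX_{a\bar h}\cong bX_a\otimes_H(kH)h$, and the Krull--Schmidt theorem completes the proof.
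\end{proof}

\begin{proposition}\label{down}
Let $G\trianglelefteq\tG$ with $A=\tG/G$ cyclic of order prime to $\ell$. Let $\Sigma$ be a group of monomial automorphisms of $k\tG$ that stabilises $kG$ and contains the twists $g\mapsto\theta(g)g$ for all characters $\theta$ of $A$. If $\tG$ has a $\Sigma$-invariant family, then so does $G$.
\end{proposition}

\begin{proof}
Let $\tilde\Omega$ be the given family. Let $b$ be a block of $kG$ with abelian defect group $P$, and let $e$ be the sum of its distinct $\tG$-conjugates. Since $\ell\nmid|A|$, every block $\tilde b$ of $k\tG e$ has $P$ as a defect group \cite{Kn}. Let $X$ be the reduced form of $\bigoplus_{\tilde b}\tilde\Omega(\tilde b)_P$. This is a splendid Rickard complex for $k\tG e$ and $kN_{\tG}(P)\Br_P(e)$.

Let $\theta$ generate the character group of $A$, and put $r=|A|$. The twist by $\theta$ fixes $e$. So Proposition \ref{normalise} provides a $k$-linear chain automorphism $u$ of $X$ with
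\[
u(gxh)=\theta(g)\theta(h)\,g\,u(x)\,h .
\]
Then $u^r$ is an automorphism of complexes of bimodules. As $\ell\nmid r$ and $k$ is algebraically closed, $u^r$ has an $r$-th root $v$ in the finite-dimensional commutative algebra $k[u^r]$. Replacing $u$ by $uv^{-1}$, we may assume $u^r=1$. The eigenspaces $X_a=\ker(u-\theta(a))$ form an $A$-grading.

By Lemma \ref{graded}, the non-contractible indecomposable summands of $bX$ are splendid Rickard complexes for $b$ and blocks of $kN_G(P)$. These blocks have the normal defect group $P$, by Lemma \ref{local}. So the summands are models of $b$, and Lemma \ref{graded} shows that they are all equivalent. Let $\Omega(b)$ be their class.

The complex $bX$ depends only on $(b,P)$, and not on the grading. By Proposition \ref{normalise}, each $\alpha\in\Sigma$ and each inner automorphism of $G$ carries it to the complex attached to $(\alpha(b),\varphi(P))$. Hence $\Omega(b)$ is independent of $P$, and $\Omega$ is $\Sigma$-invariant.
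\end{proof}

\begin{lemma}\label{central}
Let $Z$ be a central $\ell$-subgroup of both $G$ and $H$. Let $Y$ be a splendid Rickard complex for $(e,f)$ with $zy=yz$ for all $z\in Z$ and $y\in Y$. Then $\bar Y=k\otimes_ZY$ is a splendid Rickard complex for the images of $e$ and $f$ in $k[G/Z]$ and $k[H/Z]$.
\end{lemma}

\begin{proof}
The vertices of the summands of the terms of $Y$ contain $\Delta Z$. So the terms are summands of modules $kU$, where $U$ is free on each side and $zu=uz$. Then $Z\backslash U$ is free on each side over $G/Z$ and $H/Z$, and $\bar Y$ has splendid terms. The same holds for $Y^*$. On such bimodules $k\otimes_Z-$ commutes with tensor products, so $\overline{Y^*}$ is inverse to $\bar Y$.
\end{proof}

\subsection{Blocks with a distinguished class of models}

Call a model \emph{concentrated} if its terms in non-zero degrees are projective bimodules.

\begin{lemma}\label{rigid}
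Two concentrated models $X,X'$ of $b$ are equivalent in each of the following cases.
\begin{enumerate}
\item[\rm(i)] The homology of $X^*\otimes_GX'$ lies in degree $0$.
\item[\rm(ii)] Both lie in degrees $-1$ and $0$, and $X^i\cong X'^i$ as left $kG$-modules for $i=-1,0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The terms of $W=X^*\otimes_GX'$ in non-zero degrees are projective, hence injective, bimodules. They split off, so $W\simeq H^0(W)$, and $H^0(W)$ is a summand of $W^0$. Thus $H^0(W)$ is a splendid Morita bimodule, and $X'\simeq X\otimes H^0(W)$.

(ii) We use the open orbit argument of \cite{DK}. Regard the two differentials as points of $\Hom_{kG}(X^{-1},X^0)$, on which $\mathrm{Aut}_{kG}(X^{-1})\times\mathrm{Aut}_{kG}(X^0)$ acts. The tangent map of the orbit map for $X$ has cokernel $H^1(\End_G^\bullet(X))=0$. So this orbit is open, and so is the orbit for $X'$. Two non-empty open subsets of an affine space meet, whence $X\cong X'$ as complexes of left modules. Then $X^*\otimes_GX'\cong\End_G^\bullet(X)$ as complexes of vector spaces, and (i) applies.
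\end{proof}

Call a block \emph{standard} if it is splendidly Morita equivalent to one of the following:
\begin{enumerate}
\item[(a)] a block with a normal defect group;
\item[(b)] the principal block of $A_5$, where $\ell=2$;
\item[(c)] the principal block of $\PSL_3(4)$, where $\ell=3$.
\end{enumerate}

\begin{proposition}\label{standard}
One can attach to each standard block $b$ a class of models $\Omega^{\st}(b)$ so that $\alpha\Omega^{\st}(b)=\Omega^{\st}(\alpha(b))$ for all monomial isomorphisms $\alpha$.
\end{proposition}

\begin{proof}
In case (a), the models that are bimodules lie in a single class, and we take this class.

Otherwise, let $B$ be the block algebra in (b) or (c). We find a model $X$ of $B$ such that
\begin{equation}\label{char}
[U\otimes_B{}^\tau X]=[X]
\end{equation}
for every $\tau\in\Gal(k/\F_\ell)$ and every splendid Morita $(B,B)$-bimodule $U$. We then put $\Omega^{\st}(b)=[V\otimes_BX]$, where $V$ is any splendid Morita bimodule between $b$ and $B$. By \eqref{char}, this is independent of $V$ and compatible with all $\alpha$. Note that $U\otimes_B{}^\tau(-)$ permutes the simple $B$-modules and preserves the Cartan matrix.

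In case (b), take Rickard's complex for $B$ and $kA_4$ \cite[\S3]{Ri96}. It is concentrated and lies in degrees $-1$ and $0$. As a complex of left modules it has the form
\[
P_1^{4}\oplus P_2^{4}\longrightarrow P_0\oplus P_1^{2}\oplus P_2^{2},
\]
where $P_0$ is the projective cover of $k$, and $P_1,P_2$ are those of the two-dimensional simple modules. The diagonal Cartan numbers are $4,2,2$. So $U\otimes_B{}^\tau(-)$ fixes $P_0$ and permutes $P_1$ and $P_2$. Lemma \ref{rigid}(ii) gives \eqref{char}.

In case (c), let $H=3^2{:}Q_8$ be a Sylow normaliser. The simple $B$-modules have dimensions $1,19,15,15,15$. Craven and Rouquier \cite[\S5]{CrR} show that the stable equivalence given by the Green correspondent $M$ of $B$, a splendid $(B,kH)$-bimodule, lifts to a standard perverse equivalence $D^b(B)\to D^b(kH)$. Its perversity function takes the values $0,2,3,3,3$ on these modules, and its filtration is given by these values.

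Write this equivalence as $X^*\otimes_B-$. Since $X$ is stably isomorphic to $M$, we may represent it by a complex whose term in degree $0$ is the sum of $M$ and a projective bimodule, and whose other terms are projective. The splitting argument of Lemma \ref{rigid}(i), applied to $X\otimes_HX^*$ and $X^*\otimes_BX$, shows that $X$ is a concentrated model.

The diagonal Cartan numbers of $B$ are $5,5,2,2,2$. The Cartan number linking a $15$-dimensional simple module to $k$ is $1$, and the one linking it to the $19$-dimensional module is $2$. So $U\otimes_B{}^\tau(-)$ preserves the perversity function and the filtration. Two perverse equivalences out of $D^b(B)$ with the same data differ by a Morita equivalence \cite[\S2.6]{Rou06}. Hence $X^*\otimes_BU\otimes_B{}^\tau X$ has homology only in degree $0$, and Lemma \ref{rigid}(i) gives \eqref{char}.
\end{proof}

\section{On unipotent blocks of general linear groups}\label{s:unip}

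In this section and the next, $\ell\nmid q$. We use Puig's theorem \cite{Puig}: if $\ell\mid q-1$ and $n<\ell$, then the principal blocks of $\GL_n(q)$ and of its subgroup of monomial matrices are Morita equivalent through an $\ell$-permutation bimodule with vertex $\Delta P$. Here $P$ is the Sylow $\ell$-subgroup of the diagonal torus, which is a normal Sylow subgroup of the monomial group.

\begin{proposition}\label{unip}
For each finite field $K$ of characteristic different from $\ell$, each finite-dimensional $K$-space $W$, and each unipotent block $b$ of $k\GL_K(W)$ with abelian defect groups, one can choose a class of models $\Omega^u(b)$ with the following property. If $\alpha$ is the monomial isomorphism given by an element of $\Gal(k/\F_\ell)$ and by conjugation with a semilinear bijection $W\to W'$, then $\alpha\Omega^u(b)=\Omega^u(\alpha(b))$.
\end{proposition}

\begin{proof}
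Write $G_m=\GL_m(q)$. Let $\alpha$ act on all the algebras $kG_m$ through an element of $\Gal(k/\F_\ell)$ on coefficients and an automorphism of $\F_q$ on matrix entries.

The unipotent characters of $G_m$ are integral combinations of the permutation characters on the cosets of standard parabolic subgroups. They form a basic set for the unipotent blocks \cite{FS,GH}. So $\alpha$ acts trivially on the Grothendieck group of these blocks. It therefore fixes each unipotent block, and each simple or projective module in it up to isomorphism.

It suffices to find, for each $q$, each $n$ and each unipotent block $b$ of $kG_n$ with abelian defect groups, one class fixed by all such $\alpha$. Indeed, this class is then fixed by all semilinear bijections of $\F_q^n$, and it can be transported unambiguously to every $\GL_K(W)$ with $|K|=q$ and $\dim W=n$.

Let $e$ be the order of $q$ modulo $\ell$. If $e=1$, then $b$ is the principal block and $n<\ell$, so $b$ is standard by Puig's theorem. Blocks of defect zero are standard too. In these cases we take $\Omega^{\st}(b)$. Assume now that $e\ge2$ and that $b$ has weight $w\geq 1$. Since the defect groups are abelian, $w<\ell$.

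\emph{Step 1: the cyclic block.} Let $b_e$ be the principal block of $kG_e$. A Sylow $\ell$-subgroup of $G_e$ is cyclic, and it has the same normaliser $H$ as its subgroup of order $\ell$. Rouquier's theorem \cite[\S10]{Rou98} then gives a splendid Rickard complex $C=(C^{-1}\to C^0)$ for $b_e$ and the principal block of $kH$, with $C^{-1}$ a projective bimodule. We take $C$ reduced. Its terms are projective left modules, so their isomorphism classes are fixed by $\alpha$. By Lemma \ref{rigid}(ii), $\alpha[C]=[C]$. Thus ${}^\alpha C^\beta\cong C\otimes_HM$ for a splendid Morita bimodule $M$.

\emph{Step 2: the Rouquier block.} We use the theorem of Miyachi and Turner (\cite{Mi}, \cite[Lemma 1, Proposition 1]{Tu}) in the form recalled in \cite[\S4]{HLZ}. There are an integer $r$, a unipotent block $f_0$ of $kG_r$ of defect zero, and a unipotent block $b'$ of $kG_{ew+r}$ of weight $w$, with the following properties. Let
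\[
N=(G_e\wr S_w)\times G_r\le G_{ew+r}
\]
be embedded by block diagonal and permutation matrices, and let $D$ be a Sylow $\ell$-subgroup of $G_e^w$. Then $f=b_e^{\otimes w}\otimes f_0$ is a block of $kN$. The $(kG_{ew+r},kN)$-bimodule $kG_{ew+r}b'$ has a unique indecomposable summand $J$ with vertex $\Delta D$, and $J$ is a splendid Morita bimodule for $(b',f)$.

The map $\alpha$ stabilises $N$, $b'$, $f$ and the $N$-class of $D$. So ${}^\alpha J\cong J$ by uniqueness. Let $V_0$ be the simple $kG_rf_0$-module. As $w<\ell$, Marcus's theorem \cite[Theorem 4.3]{Ma96} shows that $(C\wr S_w)\boxtimes V_0$ is a model of $f$, with $H\wr S_w$ acting on the right. Its class is fixed by $\alpha$, because $\alpha$ fixes $S_w$ and $V_0$, and
\[
(C\otimes_HM)\wr S_w\cong(C\wr S_w)\otimes_{H\wr S_w}(M\wr S_w).
\]
Hence $\omega=J\otimes[(C\wr S_w)\boxtimes V_0]$ is a class of models of $b'$ fixed by every $\alpha$.

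\emph{Step 3: blocks of the same weight.} By \cite[Theorem 7.18]{CR} there is a splendid Rickard complex $Y$ for $(b,b')$. It is a tensor product of block components of complexes $\Theta$, defined as follows (\cite[\S6.1, \S7.3]{CR}; see also \cite[\S3]{HLZ}).

Let $V_m\le G_m$ consist of the upper unitriangular matrices whose off-diagonal entries lie in the last column, and let $D_m=\{\mathrm{diag}(1,\dots,1,*)\}$. Write $e_S$ for the averaging idempotent of an $\ell'$-subgroup $S$, and put $\varepsilon_m=e_{V_mD_m}$. The adjoint functors $E$ and $F$ are given by the unipotent parts of the bimodules $kG_m\varepsilon_m$ and $\varepsilon_mkG_m$. The unit of the adjunction is $x\mapsto\varepsilon_mx$ and the counit is multiplication. Endomorphisms of $E$ and $E^2$ are given by right multiplication with
\[
\hat X_m=q^{m-1}\varepsilon_m\,e_{{}^tV_m}\,\varepsilon_m,\qquad
\hat T_{m-1}=q\,\varepsilon_m\varepsilon_{m-1}\,(m-1,m)\,\varepsilon_m\varepsilon_{m-1},
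\]
and they act on $F$ and $F^2$ by adjunction. Let $E_a$ and $F_a$ be the generalised $a$-eigenspaces of $\hat X$. The eigenvalues $a$ lie in $\F_\ell$ \cite[Proposition 3.1]{HLZ}. The terms of $\Theta$ are the images, in the bimodules $E_a^iF_a^j$, of certain polynomials in the operators $\hat T$ with coefficients in $\F_\ell$. The differentials are restrictions of maps given by the counit.

Now $\alpha$ fixes $\varepsilon_m$, $\hat X_m$, $\hat T_{m-1}$ and every unipotent block. Applying $\alpha$ to each tensor factor gives semilinear automorphisms of the bimodules $E^iF^j$, and these commute with $\hat X$, $\hat T$, the unit and the counit. They therefore restrict to an isomorphism ${}^\alpha\Theta\cong\Theta$. So ${}^\alpha Y\cong Y$, and we may take $\Omega^u(b)=Y\otimes\omega$.
\end{proof}

\section{On general blocks of linear groups}\label{s:jordan}

Let $V=\F_q^n$, $\tG=\GL(V)$ and $\Sigma=\Sigma(\tG)$. Put $\bar V=V\otimes_{\F_q}\bar\F_q$. Let $F$ denote the Frobenius map of $\bar V$ and of $\mathbf G=\GL(\bar V)$.

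\subsection{A canonical Deligne--Lusztig complex}

Let $K=K_1\times\dots\times K_r$ be a unital $\F_q$-subalgebra of $\End_{\F_q}(V)$ that is a product of fields. Let $V=\bigoplus V_i$ be the corresponding decomposition. Put $\mathbf L=C_{\mathbf G}(K)$ and
\[
L=\mathbf L^F=\prod_i\GL_{K_i}(V_i).
\]
The eigenspaces of $K_i$ on $\bar V_i$ are permuted cyclically by $F$. Choose one of them, $W_i$, and form the flag
\[
W_i\subset W_i\oplus FW_i\subset W_i\oplus FW_i\oplus F^2W_i\subset\dots\subset\bar V_i .
\]
Let $\mathbf R$ be the stabiliser of these flags in $\mathbf M=\prod_i\GL(\bar V_i)$. An ordering of the $V_i$ gives an $F$-stable parabolic subgroup $\mathbf U\rtimes\mathbf M$ of $\mathbf G$. Then $\mathbf P=\mathbf U\rtimes\mathbf R$ is a parabolic subgroup with Levi complement $\mathbf L$. Let $\mathbf V$ be its unipotent radical, and set
\[
\bY_{\mathbf P}=\{g\mathbf V\in\mathbf G/\mathbf V\mid g^{-1}F(g)\in\mathbf VF(\mathbf V)\},\qquad C_K=\GG(\bY_{\mathbf P},k).
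\]
Here $\GG$ is the cohomology complex of Rickard and Rouquier \cite{Ri94,Rou02}. It is a complex of splendid $(k\tG,kL)$-bimodules, well defined up to homotopy. It is obtained from a complex over $\F_\ell$ by extension of scalars. Being constructed from the \'etale site, it is unchanged by equivariant universal homeomorphisms.

\begin{proposition}\label{DL}
\begin{enumerate}
\item[\rm(i)] The homotopy type of $C_K$ depends only on $K$.
\item[\rm(ii)] The complex $C_K$ can be chosen graded by $\tG/\SL(V)=\F_q^\times$, with each scalar matrix acting in the same way on both sides.
\item[\rm(iii)] For $\alpha\in\Sigma$ as in \eqref{alpha}, we have ${}^\alpha C_K\simeq C_{\gamma K\gamma^{-1}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $U=\mathbf U^F$ and $M=\mathbf M^F$, and let $\bY_{\mathbf R}$ be the Deligne--Lusztig variety of $\mathbf R$ in $\mathbf M$. Transitivity gives $\bY_{\mathbf P}\cong\tG/U\times_M\bY_{\mathbf R}$, so
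\[
C_K\simeq k\tG e_U\otimes_M\GG(\bY_{\mathbf R},k).
\]
Up to isomorphism, the bimodule $k\tG e_U$ is independent of $\mathbf U$ \cite{DD,HL}.

Replacing each $W_i$ by $F^{a_i}W_i$ replaces $\mathbf R$ by its image under the endomorphism $(F^{a_1},\dots,F^{a_r})$ of $\mathbf M$. This endomorphism is bijective, commutes with $F$, stabilises $\mathbf L$ and is the identity on $M$. It induces an $M\times L^\op$-equivariant universal homeomorphism between the two varieties. So the second factor is also independent of the choices.

(ii) For $g\mathbf V\in\bY_{\mathbf P}$, the element $\det g$ is well defined and lies in $\F_q^\times$. Let $\bY_1$ be the open and closed subvariety where it equals $1$, and let $\mathcal D=\{(g,l)\mid\det g\det l=1\}\le\tG\times L^\op$. Then $\bY_{\mathbf P}$ is induced from the $\mathcal D$-variety $\bY_1$, on which $\Delta Z(\tG)$ acts trivially. Form $\GG(\bY_1,k)$ for the group $\mathcal D/\Delta Z(\tG)$, inflate it to $\mathcal D$ and induce it to $\tG\times L^\op$.

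(iii) We treat $\tau$, $\lambda$ and $\gamma$ separately. The complex is stable under $\tau$ because it is defined over $\F_\ell$. Multiplication by $\chi(a)$ on the component of degree $a$ identifies it with its twist by $\lambda=\chi\circ\det$.

Finally, let $\gamma$ be semilinear with respect to $x\mapsto x^{p^j}$, where $p$ is the characteristic of $\F_q$. Extend $\gamma$ to $\bar V$ using the same power map on $\bar\F_q$. The extension commutes with $F$, so it carries the chosen flags for $K$ to flags of the same kind for $\gamma K\gamma^{-1}$. Conjugation by it is a bijective endomorphism of $\mathbf G$, and it induces a universal homeomorphism between the corresponding varieties. Now apply (i).
\end{proof}

\subsection{The Jordan decomposition}

A \emph{datum} is a pair $(K,\theta)$, where $K$ is as above and $\theta=(\theta_i)$ is a character $K^\times\to k^\times$, such that the only $\F_q$-isomorphisms $K_i\to K_j$ carrying $\theta_i$ to $\theta_j$ are the identity maps of the $K_i$. We regard $\theta$ as a character of $L$ through the determinants over the fields $K_i$. Let $\beta_\theta$ be the automorphism $g\mapsto\theta(g)^{-1}g$ of $kL$. Let $f_1$ be the sum of the unipotent blocks of $kL$, and put $f_\theta=\beta_\theta(f_1)$.

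Under duality, the $\tG$-classes of data correspond to the classes of semisimple $\ell'$-elements $s$ of the dual group. The Levi subgroup $\mathbf L$ is dual to the centraliser of $s$, and $f_\theta$ is the idempotent $e_s^L$ of Brou\'e and Michel \cite{BM}. The Jordan decomposition for a Levi subgroup whose dual contains the full centraliser of $s$ (\cite[\S7]{BDR}; see also \cite[Theorem A]{Ruh}) thus takes the following form.

\begin{theorem}[Bonnaf\'e--Dat--Rouquier]\label{BDR}
There are pairwise orthogonal central idempotents $e_{K,\theta}$ of $k\tG$, indexed by the $\tG$-classes of data and with sum $1$, such that $C_Kf_\theta\simeq e_{K,\theta}C_Kf_\theta$ is a splendid Rickard complex for $(e_{K,\theta},f_\theta)$.
\end{theorem}

Let $\alpha\in\Sigma$ be as in \eqref{alpha}, and let $\alpha_0$ be given by the same $\tau$ and $\gamma$ with $\lambda=1$. Define
\[
K'=\gamma K\gamma^{-1},\qquad\theta'(\gamma x\gamma^{-1})=\tau(\theta(x))\,\chi(N_{K/\F_q}(x))^{-1}\quad(x\in K^\times).
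\]
Then $(K',\theta')$ is a datum, and $\alpha\beta_\theta=\beta_{\theta'}\alpha_0$ on $kL$. So $\alpha(f_\theta)=f_{\theta'}$, and Proposition \ref{DL} gives
\begin{equation}\label{transport}
{}^\alpha(C_Kf_\theta)\simeq C_{K'}f_{\theta'},\qquad\alpha(e_{K,\theta})=e_{K',\theta'} .
\end{equation}

\subsection{Subgroups of $\ell$-power index}

Let $\SL(V)\le G^+\le\tG$ with $|\tG:G^+|$ a power of $\ell$, and let $Z\le G^+$ be an $\ell$-group of scalars. Put $L^+=L\cap G^+$ and $\bar L=L^+/Z$. Since $\det L=\F_q^\times$, we have $\tG=G^+L$. Central idempotents are supported on $\ell$-regular elements, so $e_{K,\theta}\in kG^+$ and $f_\theta\in kL^+$. Bars will denote images modulo $Z$.

\begin{lemma}\label{levi}
For every $K$ and every block $c$ of $k\bar L\bar f_1$ with abelian defect groups, one can choose a class of models $\Omega_K(c)$ so that $\alpha_0\Omega_K(c)=\Omega_{\gamma K\gamma^{-1}}(\alpha_0(c))$ for all $\tau$ and $\gamma$.
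\end{lemma}

\begin{proof}
Suppose first that $\ell\nmid q-1$. Then $\bar L=L$, and $c$ is a tensor product of unipotent blocks $c_i$ of the groups $\GL_{K_i}(V_i)$. Let $\Omega_K(c)$ be the outer tensor product of the classes $\Omega^u(c_i)$. The map $\gamma$ sends each $V_i$ semilinearly onto one of the summands belonging to $\gamma K\gamma^{-1}$. So Proposition \ref{unip} gives the claim.

Suppose now that $\ell\mid q-1$. Then $f_1$ is the principal block of $kL$ \cite[Remark 7.19]{CR}, and hence of $kL^+$. So $c$ is the principal block of $k\bar L$, and $\bar L$ has abelian Sylow $\ell$-subgroups. We shall find a decomposition $\bar L=S\times R$, respected by every $\gamma$, in which $R$ is abelian and the principal block of $kS$ is standard. The outer tensor product of the two classes $\Omega^{\st}$ then has the required property. Put $m_i=\dim_{K_i}V_i$.

\emph{Case 1: all $m_i<\ell$.} Here $\GL_{K_i}(V_i)=S_i\times Z_i$, where $S_i$ consists of the elements whose determinant has order prime to $\ell$, and $Z_i$ is the Sylow $\ell$-subgroup of $K_i^\times$. Put $S=\prod S_i$ and $R=(L^+\cap\prod Z_i)/Z$. The group $\Delta Z_i$ acts trivially on Puig's bimodule, since it is central and lies in the vertex. By Lemma \ref{central}, the principal block of $S_i\cong\GL_{K_i}(V_i)/Z_i$ is standard of type (a). The same then holds for $S$.

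\emph{Case 2: some $m_i\ge\ell$, say $m_1\ge\ell$.} Let $\SL_\ell(K_1)\le L^+$ act naturally on an $\ell$-dimensional $K_1$-subspace of $V_1$, and trivially on a $K$-stable complement in $V$. Its Sylow $\ell$-subgroups are non-abelian, and their derived subgroups lie in $Z$. So it contains a non-trivial scalar of $V$, and the complement is zero. Thus $K$ is a field, $L=\GL_\ell(K)$, the group $Z$ contains the centre of $\SL_\ell(K)$, and $\PSL_\ell(K)$ has abelian Sylow $\ell$-subgroups.

For $\ell=2$ this means $|K|\equiv\pm3\pmod 8$. For odd $\ell$, let $\zeta$ generate the Sylow $\ell$-subgroup of $K^\times$. The $\ell$-cycle and $\mathrm{diag}(\zeta,\zeta^{-1},1,\dots,1)$ generate an $\ell$-group whose derived subgroup contains $\mathrm{diag}(\zeta,\zeta^{-2},\zeta,1,\dots,1)$. This matrix is scalar only if $\ell=3$ and $\zeta^3=1$. So $\ell=3$ and $|K|\equiv4,7\pmod9$.

In both cases $\PGL_\ell(K)$ has non-abelian Sylow $\ell$-subgroups and contains $\PSL_\ell(K)$ with index $\ell$. So the image of $L^+$ in $\PGL_\ell(K)$ is $\PSL_\ell(K)$. It follows that $\bar L=S\times R$, where $S\cong\PSL_\ell(K)$ is the image of $\SL_\ell(K)$ and $R=(L^+\cap K^\times)/Z$.

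For $\ell=2$, the principal block of $kS$ is splendidly Morita equivalent to that of $A_4$ or $A_5$, according as $|K|\equiv3$ or $5\pmod 8$ \cite[\S5]{KoL}. For $\ell=3$, it is splendidly Morita equivalent to that of $\PSL_3(4)$ \cite{Ku}. So it is standard.
\end{proof}

\begin{proposition}\label{plus}
The group $G^+/Z$ has a $\Sigma$-invariant family.
\end{proposition}

\begin{proof}
The blocks of $k[G^+/Z]$ are the images $\bar b$ of the blocks $b$ of $kG^+$. Suppose that $\bar b$ has abelian defect groups, and choose a datum with $be_{K,\theta}=b$. By Proposition \ref{DL}(ii), the complex $e_{K,\theta}C_Kf_\theta$ is $\tG/G^+$-graded.

Let $Y$ be a non-contractible indecomposable summand of $bC_Kf_\theta$, regarded as a complex of $(kG^+,kL^+)$-bimodules. By Theorem \ref{BDR} and Lemma \ref{graded}, $Y$ is a splendid Rickard complex for $b$ and a block of $kL^+f_\theta$. By Lemma \ref{central}, $\bar Y$ is a splendid Rickard complex for $(\bar b,\beta_\theta(c))$, where $c$ is a block of $k\bar L\bar f_1$. By Lemma \ref{local}, $c$ has abelian defect groups. Define
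\[
\Omega(\bar b;K,\theta)=\bar Y\otimes\beta_\theta\Omega_K(c).
\]

Any other choice of $Y$ has the form $Y\otimes_{L^+}(kL^+)h$ with $h\in L$. Conjugation by $h$ commutes with $\beta_\theta$, and it preserves $\Omega_K$ by Lemma \ref{levi}. So the class is independent of $Y$.

By \eqref{transport}, Lemma \ref{levi} and the identity $\alpha\beta_\theta=\beta_{\theta'}\alpha_0$, we have
\[
\alpha\Omega(\bar b;K,\theta)=\Omega(\alpha(\bar b);K',\theta')\qquad(\alpha\in\Sigma).
\]
Since $\tG=G^+L$ and $L$ centralises $K$, the data with $be_{K,\theta}=b$ form a single $G^+$-class. Inner automorphisms fix all blocks and all classes of models. So the last formula shows first that $\Omega(\bar b;K,\theta)$ is independent of the datum, and then that the resulting family is invariant.
\end{proof}

The special choice of $\mathbf P$ matters, although the Morita equivalence of \cite{BDR} is independent of the parabolic subgroup.

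\begin{example}\label{ex}
Let $n=4$, $q=3$, $\ell=5$ and $K=\F_{81}$, and let $\theta$ have order $16$. Then $\mathbf L$ is a Coxeter torus. Among the Borel subgroups containing it, some give varieties of dimension $3$ and some give varieties of dimension $5$, as these are the lengths of the $4$-cycles in $S_4$. After multiplication by $f_\theta$, the corresponding complexes have their homology in degree $3$ and in degree $5$ respectively. Let $P$ be the Sylow $5$-subgroup of $L$. In both cases the fixed point set of $\Delta P$ on the variety is $L$, so the Brauer construction at $\Delta P$ is $kLf_\theta$ in degree $0$. Hence the two complexes are not homotopy equivalent, even after a shift.
\end{example}

\section{Proofs of Theorems \ref{main} and \ref{equiv}}

We begin with an observation. Let $Z'$ be a central $\ell'$-subgroup of a finite group $H$. The bimodule $k[H/Z']$ gives a splendid Morita equivalence between each block of $H/Z'$ and a block of $H$. It is stable under every monomial automorphism of $kH$ that stabilises $Z'$ and whose character is trivial on $Z'$. So a family on $H$ that is invariant under a group of such automorphisms gives an invariant family on $H/Z'$.

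\begin{proof}[Proof of Theorem \ref{equiv}]
Let $G^+/G$ be the Hall $\ell'$-subgroup of the cyclic group $\GL_n(q)/G$, and let $Z_\ell$ be the Sylow $\ell$-subgroup of $Z$. By Proposition \ref{plus}, $G^+/Z_\ell$ has a $\Sigma$-invariant family. Every character of $G^+/G$ has the form $\chi\circ\det$. So Proposition \ref{down} gives a $\Sigma$-invariant family on $G/Z_\ell$. By the observation, $G/Z$ has a $\Sigma(G/Z)$-invariant family $\Omega$. Put $X_{b,P}=\Omega(b)_P$ and apply Proposition \ref{normalise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{descent}, it suffices to find a Galois-invariant family on $G/Z$. For $\ell\nmid q$ we have just constructed one.

Let $\ell\mid q$. Then $Z$ is an $\ell'$-group, so by the observation we may assume $Z=1$. Each block of $G$ has either trivial or Sylow defect groups, because this holds for $\SL_n(q)$ \cite{Da} and $|G:\SL_n(q)|$ is prime to $\ell$. If $n\ne2$, every block with abelian defect groups therefore has defect zero, and we use $\Omega^{\st}$.

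Let $n=2$. Conjecture \ref{conj} holds for $\SL_2(q)$ and $\GL_2(q)$ by \cite[Theorem 1.1]{HLZ2}. So these two groups have Galois-invariant families, by Proposition \ref{descent}.

Suppose that $|\GL_2(q):G|$ is even. Then $\det G$ consists of squares, so $G=\SL_2(q)Z_0$, where $Z_0$ is the group of scalars in $G$. Outer tensor products give a Galois-invariant family on $\SL_2(q)\times Z_0$. The observation carries it to the quotient $G$.

Suppose that $|\GL_2(q):G|$ is odd, and let $\Omega$ be a Galois-invariant family on $\GL_2(q)$. Let $\mathcal X$ be the group of twists by the characters $\chi\circ\det$ with $\chi$ of odd order. The centre of $\GL_2(q)$ is an $\ell'$-group, and it acts on each block through a single character. Twisting by $\chi\circ\det$ multiplies this character by $\chi^{-2}$. So $\mathcal X$ acts freely on the blocks, and those whose central character has $2$-power order form a Galois-stable set of orbit representatives. For such a representative $b$ and for $\xi\in\mathcal X$, put $\Omega'(\xi(b))=\xi\Omega(b)$. The family $\Omega'$ is invariant under the group generated by $\mathcal X$ and $\Gal(k/\F_\ell)$. Proposition \ref{down} now gives a Galois-invariant family on $G$.
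\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Boltje} R. Boltje, The Brou\'e invariant of a $p$-permutation equivalence, preprint.

\bibitem{BP} R. Boltje, P. Perepelitsky, $p$-permutation equivalences between blocks of group algebras, arXiv:2007.09253.

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and Deligne--Lusztig varieties II, Ann. of Math. (2) \textbf{185} (2017), arXiv:1511.04714.

\bibitem{Br85} M. Brou\'e, On Scott modules and $p$-permutation modules: an approach through the Brauer morphism, Proc. Amer. Math. Soc. \textbf{93} (1985) 401--408.

\bibitem{BM} M. Brou\'e, J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, J. Reine Angew. Math. \textbf{395} (1989) 56--67.

\bibitem{CR} J. Chuang, R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, Ann. of Math. (2) \textbf{167} (2008) 245--298.

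\bibitem{CrR} D. A. Craven, R. Rouquier, Perverse equivalences and Brou\'e's conjecture, Adv. Math. \textbf{248} (2013) 1--58.

\bibitem{Da} S. W. Dagger, On the blocks of the Chevalley groups, J. London Math. Soc. (2) \textbf{3} (1971) 21--29.

\bibitem{DK} R. Dehy, B. Keller, On the combinatorics of rigid objects in 2-Calabi--Yau categories, Int. Math. Res. Not. (2008).

\bibitem{DD} R. Dipper, J. Du, Harish-Chandra vertices, J. Reine Angew. Math. \textbf{437} (1993) 101--130.

\bibitem{DH} Y. Du, X. Huang, The refined Brou\'e conjecture for RoCK blocks of double covers of symmetric and alternating groups, arXiv:2510.02147.

\bibitem{FS} P. Fong, B. Srinivasan, The blocks of finite general linear and unitary groups, Invent. Math. \textbf{69} (1982) 109--153.

\bibitem{GH} M. Geck, G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, J. Reine Angew. Math. \textbf{418} (1991) 173--188.

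\bibitem{HL} R. B. Howlett, G. I. Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups, J. Algebra \textbf{165} (1994) 172--183.

\bibitem{HKlein} X. Huang, Descent of equivalences for blocks with Klein four defect groups, arXiv:2106.03809.

\bibitem{HAlt} X. Huang, Descent of splendid Rickard equivalences in alternating groups, arXiv:2111.10922.

\bibitem{H24} X. Huang, Virtual Morita equivalences and Brauer character bijections, Arch. Math. (2024), doi:10.1007/s00013-024-02010-z.

\bibitem{HLZ2} X. Huang, P. Li, J. Zhang, The strengthened Brou\'e abelian defect group conjecture for $\SL(2,p^n)$ and $\GL(2,p^n)$, J. Algebra \textbf{633} (2023) 114--137.

\bibitem{HLZ} X. Huang, P. Li, J. Zhang, Descent of splendid Rickard equivalences in $\GL_n(q)$, arXiv:2302.12129.

\bibitem{KL} R. Kessar, M. Linckelmann, Descent of equivalences and character bijections, Springer Proc. Math. Stat. \textbf{242} (2018) 181--212.

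\bibitem{Kn} R. Kn\"orr, Blocks, vertices and normal subgroups, Math. Z. \textbf{148} (1976) 53--60.

\bibitem{KoL} S. Koshitani, C. Lassueur, Splendid Morita equivalences for principal 2-blocks with dihedral defect groups, arXiv:1712.09274.

\bibitem{Ku} N. Kunugi, Morita equivalent 3-blocks of the 3-dimensional projective special linear groups, Proc. London Math. Soc. \textbf{80} (2000) 575--589.

\bibitem{Ma96} A. Marcus, On equivalences between blocks of group algebras: reduction to the simple components, J. Algebra \textbf{184} (1996) 372--396.

\bibitem{Ma04} A. Marcus, Brou\'e's abelian defect group conjecture for alternating groups, Proc. Amer. Math. Soc. \textbf{132} (2004) 7--14.

\bibitem{Miller} S. K. Miller, Galois descent of splendid Rickard equivalences for blocks of $p$-nilpotent groups, arXiv:2405.16061.

\bibitem{Mi} H. Miyachi, Unipotent blocks of finite general linear groups in non-defining characteristic, PhD thesis, Chiba University, 2001.

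\bibitem{Puig} L. Puig, Alg\`ebres de source de certains blocs des groupes de Chevalley, Ast\'erisque \textbf{181--182} (1990) 221--236.

\bibitem{Ri94} J. Rickard, Finite group actions and \'etale cohomology, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{80} (1994) 81--94.

\bibitem{Ri96} J. Rickard, Splendid equivalences: derived categories and permutation modules, Proc. London Math. Soc. \textbf{72} (1996) 331--358.

\bibitem{Rou98} R. Rouquier, The derived category of blocks with cyclic defect groups, Lecture Notes in Math. \textbf{1685}, Springer, 1998, 199--220.

\bibitem{Rou02} R. Rouquier, Complexes de cha\^{\i}nes \'etales et courbes de Deligne--Lusztig, J. Algebra \textbf{257} (2002) 482--508.

\bibitem{Rou06} R. Rouquier, Derived equivalences and finite dimensional algebras, Proceedings of the ICM (Madrid, 2006), arXiv:math/0603356.

\bibitem{Ruh} L. Ruhstorfer, Derived equivalences and equivariant Jordan decomposition, arXiv:2010.04468.

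\bibitem{Tu} W. Turner, Equivalent blocks of finite general linear groups in non-describing characteristic, J. Algebra \textbf{247} (2002) 244--267.

\end{thebibliography}
\end{document}
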